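# Optimal non-adapted sparse approximation of PDEs with stochastic inputs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study polynomial chaos approximations of PDEs with random coefficients, computed from $N$ plain Monte Carlo samples of the solution. Suppose that the terms of the coefficient are bounded by a nonincreasing $\ell_q$ sequence, $0<q\le1$. We prove that one parameter-free convex program with $N^{1+o(1)}$ unknowns attains the root-mean-square error $O(N^{1/2-1/q})$, uniformly over the class and for all $q$ at once. No adaptive choice of sample points gives a better order. Earlier bounds for independent samples lose at least one logarithm, and this loss was suspected to be necessary. We also prove that $\ell_1$-minimization recovers all $S$-sparse Legendre expansions of order $p$ in $P$ terms from $C\,3^pS\ln(eP/S)$ samples. Neither the factor $S\ln(eP/S)$ nor exponential growth in $p$ can be avoided.

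**Keywords:** Polynomial chaos; Stochastic PDE; Compressive sampling; Group sparsity; Optimal recovery

## 1. Introduction

The inputs of an engineering model are rarely known exactly. Propagating their uncertainty is expensive when it has many independent sources and each evaluation of the model requires a large deterministic solver. Methods that treat the solver as a black box are then preferred, and their cost is the number $N$ of solver calls.

Monte Carlo sampling is the simplest such method, but its averages converge slowly. Galerkin and collocation schemes based on polynomial chaos (PC) converge much faster, provided that the important PC modes are identified. For elliptic equations these modes are few [13, 24]. Doostan and Owhadi [16] proposed to find them from Monte Carlo samples by compressive sampling. Their Theorem 3.1 concerns $S$-sparse Legendre expansions of order $p$ in $P$ terms and asks for $N>64\cdot9^pS\ln P$. Their main result, Theorem 3.3, applies it to an elliptic PDE with exponentially decaying coefficient terms. It gives every algebraic rate in $N/(9^p\ln P)$, down to an error floor determined by the number of random inputs.

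Both results have since been sharpened. The restricted isometry approach [22, 25] replaces $9^p$ by $3^p$, and the bound of [10] gives $N\gtrsim3^pS\ln^2(3^pS)\ln P$. For one fixed coefficient vector, $3^pS\ln P$ samples suffice [18]. Burstein, Iosevich and Krause [11] recently reached $S\ln S\,\ln(eP/S)$ for flat orthogonal matrices, where the factor $\ln S$ is necessary in general [9]. The small-ball method [19] can avoid that factor at fixed $p$, but with a larger base in place of $3$.

For the PDE, weighted $\ell_1$-minimization gives algebraic rates that do not depend on the dimension [12, 14, 21]. Let the coefficient terms be bounded by a nonincreasing sequence $b\in\ell_q$. For the associated class of holomorphic functions, Adcock, Dexter and Moraga proved the lower bound $N^{1/2-1/q}$ [4]. From independent samples they obtained $(N/\ln N)^{1/2-1/q}$ when $b$ is known. When $b$ is unknown they lose at least four logarithms [5], as does the recent paper [3]. Uniformly over $\|b\|_q\le1$, the bounds of [5] lose a small power of $N$. With known $b$, logarithms can be removed by using specially selected weighted points [7, 15]. For independent points, the authors of [5, §4.3] suspected that $(N/\ln N)^{1/2-1/q}$ is the best possible rate.

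We show that no logarithm is needed. The approximation constructed here is

- **Non-intrusive and non-adapted:** it uses independent samples from the input distribution.
- **Universal:** it needs no knowledge of $b$, $q$, a polynomial order or an error tolerance.
- **Optimal:** its error is $O(N^{1/2-1/q})$, and no adaptive sampling of the PDE does better.
- **Tractable:** it solves a convex program with $N^{1+o(1)}$ unknowns.

The same analysis reduces the sample size for the original $\ell_1$-minimization problem of [16] to $C\,3^pS\ln(eP/S)$.

Our proofs describe the level sets of a polynomial by a short record of corrections, made from large amplitudes to small. This device, and its use with a second independent sample, are due to [11] and are related to sample compression [20]. We add three ingredients. First, the predictor is kept in a convex set on which a fourth-moment bound holds, which cancels the logarithmic cost of the record. Second, the polynomial is split differently at each amplitude. Third, the PC modes are collected into a small number of groups.

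Section 2 describes the problem. Sections 3.1–3.4 state the results, Section 3.5 proves them, and Section 3.6 discusses the cost. Section 4 gives two examples that show their sharpness.

## 2. Problem setup

Let $\mathcal D\subset\mathbb R^D$ be a bounded Lipschitz domain and $f\in H^{-1}(\mathcal D)$. For $y\in\Gamma:=[-1,1]^{\mathbb N}$, let $u(y)\in H_0^1(\mathcal D)$ solve
$$-\nabla\cdot(a(x,y)\nabla u)=f,\qquad a(x,y)=\bar a(x)+\sum_{i\ge1}y_ia_i(x),\tag{1}$$
where $\bar a\in L^\infty(\mathcal D)$. We make three assumptions.

*A-I.* $a(x,y)\ge a_{\min}>0$ on $\mathcal D\times\Gamma$.

*A-II.* $\|a_i\|_{L^\infty}\le\frac12a_{\min}b_i$ for a nonincreasing sequence $b\in\ell_q$, where $0<q\le1$.

*A-III.* The variables $y_i$ are independent and uniform on $[-1,1]$.

**Remark:** The setting of [16] is the case in which $a_i=0$ for $i>d$ and $b_i\le c_1e^{-c_2i^\kappa}$, with $\kappa=1/D$.

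Only the following property of (1) is used for the upper bounds. Let $V$ be a real separable Hilbert space, and let $E_\rho$ be the open ellipse with foci $\pm1$ and semi-axis sum $\rho$. Call a finite family of radii $(\rho_i)_{i\in U}$ *admissible* if $\rho_i>1$ and $\sum_{i\in U}b_i(\rho_i-1)\le1$.

**Definition.** The class $\mathcal H(b)$ consists of the maps $u:\Gamma\to V$, continuous for the product topology, with the following property. For every admissible family and every value of the other variables, $u$ extends holomorphically in $(y_i)_{i\in U}$ to $\prod_{i\in U}E_{\rho_i}$, with norm at most one.

This class contains the $(b,1)$-holomorphic functions of [4, 5]. On an admissible polyellipse we have $\operatorname{Re}a\ge a_{\min}/2$. By the Lax–Milgram lemma, the solution of (1) therefore lies in $(2\|f\|_{H^{-1}}/a_{\min})\,\mathcal H(b)$, with $V=H_0^1(\mathcal D)$.

## 3. Numerical approach

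### 3.1. Polynomial chaos discretization

Let $\psi_n$ be the orthonormal Legendre polynomials. For a finitely supported multi-index $\alpha$, put
$$\psi_\alpha(y)=\prod_i\psi_{\alpha_i}(y_i),\qquad\theta_\alpha:=\|\psi_\alpha\|_{L^\infty}^2=\prod_i(2\alpha_i+1)\le3^{|\alpha|},$$
where $|\alpha|=\sum_i\alpha_i$. The PC coefficients of $u$ are $c_\alpha=\mathbb E[u\psi_\alpha]$.

The sample points $y^{(1)},\dots,y^{(N)}$ are independent copies of $y$. For a finite index set $\Lambda$ we write
$$u_c=\sum_{\alpha\in\Lambda}c_\alpha\psi_\alpha,\qquad\Psi[j,\alpha]=\psi_\alpha(y^{(j)}).$$
For vectors with entries in $V$, the norm $\|\cdot\|_2$ is the Euclidean norm of the $V$-norms of the entries. Constants denoted by $C$ may change from line to line. They are absolute unless a dependence is stated.

### 3.2. Sparse recovery by $\ell_1$-minimization

Let $\Lambda$ consist of the $P=\binom{p+d}{p}$ multi-indices in $d$ variables with $|\alpha|\le p$. Let $W$ be the diagonal matrix of the column norms of $\Psi$. The problem studied in [16] is
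$$(P_{1,\delta}):\qquad\min_c\|Wc\|_1\quad\text{subject to}\quad\|\Psi c-\mathbf u\|_2\le\delta .$$
Write $\sigma_S(c)$ for the $\ell_1$-distance from $c$ to the $S$-sparse vectors.

**Theorem 3.1 (Uniform stability of $(P_{1,\delta})$).** *Let $p,d\ge1$ and $1\le S\le P$, and suppose that*
$$N\ge C\,3^pS\ln(eP/S).$$
*With probability at least $1-5\exp\big(-N/(C3^p\min\{S,3^p\})\big)$, the following holds for all $c^0\in\mathbb R^P$, $\mathbf u\in\mathbb R^N$ and $\delta\ge\|\Psi c^0-\mathbf u\|_2$. Every solution $c^{1,\delta}$ of $(P_{1,\delta})$ satisfies*
$$\|c^{1,\delta}-c^0\|_2\le C\Big(\frac{\sigma_S(c^0)}{\sqrt S}+\frac{\delta}{\sqrt N}\Big).\tag{2}$$

In particular, suppose that $\mathbf u$ contains the samples of a function $u$ that is uniformly within $\epsilon$ of an $S$-sparse expansion. For $\delta\ge\sqrt N\epsilon$, the $L^2$ error is then at most $\epsilon+C\delta/\sqrt N$.

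**Remark:** The estimate of [16] is stated for every $\delta\ge0$. We impose the usual requirement that $c^0$ be feasible. The program of Section 3.4 has no tolerance at all.

### 3.3. Group sparsity of the solution

Divide the variables into the dyadic blocks $\{2^k,\dots,2^{k+1}-1\}$, $k\ge0$. Two multi-indices belong to the same *group* if one is obtained from the other by permuting entries within each block. Every group $G$ is finite, and $\theta_\alpha$ has a constant value $\theta_G$ on it. Define
$$w_G^2:=|G|\,\theta_G^{10},\qquad\Lambda_N:=\bigcup\{G:w_G^2\le N\},\qquad\|c\|_w:=\sum_Gw_G\|c_G\|_2 .$$

**Lemma 3.2 (Number of groups).** *The sum $Z:=\sum_Gw_G^{-1/2}$ is finite. The set $\Lambda_N$ contains at most $ZN^{1/4}$ groups, and $|\Lambda_N|\le C_\epsilon N^{1+\epsilon}$ for every $\epsilon>0$.*

**Lemma 3.3 (Group summability).** *Let $b\in\ell_q$ be nonincreasing, $0<q\le1$. There are numbers $\beta_G$, depending only on $b$, such that $\|c_\alpha\|_V\le\beta_G$ for all $u\in\mathcal H(b)$ and $\alpha\in G$, and*
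$$M_q:=\sum_Gw_G^2\beta_G^q<\infty .$$
*For $q<1$, $M_q$ is bounded in terms of $q$ and an upper bound for $\|b\|_q$. If $b_i\le c_1e^{-c_2i^\kappa}$, then $\ln M_q\le C(c_1,c_2,\kappa)\,q^{-1/\kappa}$ for all $q\in(0,1]$.*

### 3.4. Stability and optimal convergence for the stochastic PDE (1)

The data are $\mathbf u=(u(y^{(j)}))_{j\le N}+\xi$. The perturbation $\xi\in V^N$ is arbitrary and may include the spatial discretization error. With $\Lambda=\Lambda_N$, let $\hat c$ be any solution of
$$(P_w):\qquad\min_{c\in V^{\Lambda_N}}\ \|c\|_w+\|\Psi c-\mathbf u\|_2,$$
and put $\hat u=u_{\hat c}$. This combines a group penalty [26] with an unsquared residual, as used for PC expansions in [1].

**Theorem 3.4 (Stability of $(P_w)$).** *There is an absolute constant $C_0$, and for every $A\ge1$ a constant $C_A$, such that the following holds with probability at least $1-C_AN^{-A}$. For every $V$, every $u=\sum c_\alpha\psi_\alpha$ with $\sum_G\theta_G^2w_G\|c_G\|_2<\infty$, every $\xi$, and every family $\mathcal S$ of groups with $\sum_{G\in\mathcal S}w_G^2\le N/C_0$,*
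$$\sqrt N\,\|u-\hat u\|_{L^2(\Gamma;V)}+\|u-\hat u\|_{L^\infty(\Gamma;V)}\le C_A\Big(\sum_{G\notin\mathcal S}\theta_G^2w_G\|c_G\|_2+\|\xi\|_2\Big).\tag{3}$$

Together with Lemma 3.3, this gives our main result.

**Theorem 3.5 (Optimal convergence).** *Let $A\ge1$. With probability at least $1-C_AN^{-A}$, simultaneously for all $0<q\le1$, all nonincreasing $b\in\ell_q$, all $u\in\mathcal H(b)$ and all $\xi$,*
$$\|u-\hat u\|_{L^2(\Gamma;V)}\le CN^{1/2-1/q}+C_A\frac{\|\xi\|_2}{\sqrt N},$$
$$\|u-\hat u\|_{L^\infty(\Gamma;V)}\le CN^{1-1/q}+C_A\|\xi\|_2 .$$
*Here $C=C(A,q,b)$. For $q<1$, it depends on $b$ only through an upper bound for $\|b\|_q$. If $b_i\le c_1e^{-c_2i^\kappa}$, the first term of each bound may be replaced by $C\exp(-(\ln N)^{1+\kappa}/C)$, with $C=C(A,c_1,c_2,\kappa)$.*

*Up to the factor $2\|f\|_{H^{-1}}/a_{\min}$ in $C$, these bounds hold for the solution of (1) under A-I, A-II and A-III.*

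**Remark:** Proposition 4.1 shows that both algebraic rates are optimal for (1). The last assertion about $b$ covers the setting of [16]. It holds uniformly in $d$ and has no error floor.

**Remark:** Let $\xi=0$ and project $\hat u$ onto the unit ball of $L^2(\Gamma;V)$. Taking $A=1/q$ gives
$$\mathbb E\sup_{\|b\|_q\le1}\ \sup_{u\in\mathcal H(b)}\|u-\hat u\|_{L^2}\le C_qN^{1/2-1/q}\qquad(q<1),$$
where $b$ ranges over nonincreasing sequences. This matches the lower bound of [4] and disproves the suspicion in [5]. Some information on the ordering of the variables is indispensable, since without it no method converges uniformly [4].

### 3.5. Proofs and their ingredients

#### 3.5.1. A fourth-moment inequality

The first lemma follows the usual inductive proof of hypercontractivity.

**Lemma 3.6.** *For $\alpha\in\Lambda$, let $\varphi_\alpha$ be a bounded function of the variables $y_i$, $i\in\operatorname{supp}\alpha$, with mean zero in each of them. Then, for real coefficients,*
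$$\Big\|\sum c_\alpha\varphi_\alpha\Big\|_{L^4}^2\le\sum\theta_\alpha^2\|\varphi_\alpha\|_{L^4}^2c_\alpha^2 .$$
*In particular, $\mathbb Eu_c^4\le(\max_\Lambda\theta_\alpha)^5\|c\|_2^4$.*

*Proof.* Let $X$ have mean zero and let $a\in\mathbb R$. Since $4aX^3\le2a^2X^2+2X^4$,
$$\mathbb E(a+X)^4\le a^4+8a^2\mathbb EX^2+3\mathbb EX^4\le(a^2+4\|X\|_{L^4}^2)^2 .$$
Apply this in the variable $y_i$, and use the triangle inequality in $L^2$ in the other variables. With $\mathbb E_i$ denoting the average over $y_i$, we get
$$\|F\|_{L^4}^2\le\|\mathbb E_iF\|_{L^4}^2+4\|F-\mathbb E_iF\|_{L^4}^2 .$$
Repeating this for every variable gives
$$\Big\|\sum c_\alpha\varphi_\alpha\Big\|_{L^4}^2\le\sum_U4^{|U|}\Big\|\sum_{\operatorname{supp}\alpha=U}c_\alpha\varphi_\alpha\Big\|_{L^4}^2 .$$
Now use the triangle and Cauchy–Schwarz inequalities, together with
$$\sum_{\operatorname{supp}\alpha=U}\theta_\alpha^{-2}=(\pi^2/8-1)^{|U|}\le4^{-|U|}.$$
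The last assertion follows from $\mathbb E\psi_\alpha^4\le\theta_\alpha$. $\square$

#### 3.5.2. Short descriptions of level sets

In this subsection and the next, $1<r\le2$, $r'=r/(r-1)$, and $\|\cdot\|_*$ is an $\ell_r$-norm on $\mathbb R^\Lambda$ with positive weights. The set $T\subset\mathbb R^\Lambda$ is nonempty, compact and convex, and
$$\|c\|_2\le1,\qquad r'\|c\|_*^2\le K\qquad(c\in T).$$
We use the inequality of Ball, Carlen and Lieb [6]:
$$\|x+z\|_*^2+\|x-z\|_*^2\ge2\|x\|_*^2+2(r-1)\|z\|_*^2 .$$
Let $\tilde c$ have least norm in a convex set that contains $c'$. Taking $x=(c'+\tilde c)/2$ and $z=(c'-\tilde c)/2$ gives
$$r'\|c'\|_*^2-r'\|\tilde c\|_*^2\ge\tfrac12\|c'-\tilde c\|_*^2 .\tag{4}$$

Let $\mathcal L$ be a finite set of powers of two, called levels, with largest element $t_*$. For $t\in\mathcal L$, let $\ell_t(c,y)$ be linear in $c$, with $|\ell_t(c,y)|\le m_t\|c\|_*$. Fix points $\zeta_1,\dots,\zeta_n\in\Gamma$.

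A *record* $R$ is a set of triples $(j,s,\iota)$ with $j\le n$, $s\in\mathcal L$ and $\iota\in\{+,-,0\}$. The three labels stand, respectively, for the constraints
$$\ell_s(c,\zeta_j)\ge2s,\qquad\ell_s(c,\zeta_j)\le-2s,\qquad|\ell_s(c,\zeta_j)|\le s .$$
Let $c_R$ be the element of $T$ of least norm $\|\cdot\|_*$ that satisfies the constraints in $R$. If there is none, let $c_R$ be a fixed element of $T$. Thus $c_R\in T$ always, and $c_R$ depends only on the points named in $R$.

Let $k_s=k_s(R)$ be the number of triples of level $s$. Let $R_t$ consist of the triples with $s\ge t$, and call $R$ a *$t$-record* if $R=R_t$. Finally, put
$$A_{R,t}=\{j:|\ell_t(c_R,\zeta_j)|\ge3t/2\}.$$

**Lemma 3.7.** *(a) For every $c\in T$ there is a record $R$ with $\sum_sk_ss^2/m_s^2\le8K$ such that, for all $t\in\mathcal L$,*
$$\{j:|\ell_t(c,\zeta_j)|\ge2t\}\subset A_{R_t,t}\subset\{j:|\ell_t(c,\zeta_j)|>t\}.\tag{5}$$

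*(b) For every $t\in\mathcal L$ and every $t$-record $R$, let $X_{R,t}>0$ be a random variable with mean at most one. Let $\lambda_s>0$, $v\ge1$ and $v_t=v+\ln(2t_*/t)$. With probability at least $1-e^{-v}$, for all such $t$ and $R$,*
$$\ln X_{R,t}\le\sum_{s\ge t}\big(k_s\ln(1/\lambda_s)+3n\lambda_s\big)+v_t .$$

*Proof.* (a) Start with the empty record and treat the levels in decreasing order. While (5) fails at some $j$ for the current record and level $t$, add the triple $(j,t,\iota)$ whose constraint $c$ satisfies. Such a triple exists, because failure requires $|\ell_t(c,\zeta_j)|\ge2t$ or $|\ell_t(c,\zeta_j)|\le t$.

The vector $c$ stays feasible. The values of $\ell_t(\cdot,\zeta_j)$ at the old and new minimizers differ by at least $t/2$. By (4), $r'\|c_R\|_*^2$ increases by at least $t^2/(8m_t^2)$. This quantity lies in $[0,K]$, so the process stops and the stated bound holds. When level $t$ is finished, the current record is $R_t$.

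(b) The sum of $\prod_s\lambda_s^{k_s}$ over all $t$-records is
$$\prod_{s\ge t}(1+\lambda_s)^{3n}\le\exp\Big(3n\sum_{s\ge t}\lambda_s\Big).$$
Apply Markov's inequality to $\sum_RX_{R,t}\prod_s\lambda_s^{k_s}$, and note that $\sum_te^{-v_t}\le e^{-v}$. $\square$

We will repeatedly use the geometric sums
$$\sum_{t\le s}t^2\le\tfrac43s^2,\qquad\sum_{2\le t\le s}\frac{t^2}{\ln t}\le\frac{2s^2}{\ln s},\qquad\sum_tt\,v_t\le Cvt_* .$$

The next lemma is where the logarithm disappears. For a Euclidean ball it is close to known bounds for heavy-tailed covariance matrices [23].

**Lemma 3.8 (Large values).** *Let $\mathcal L\subset[\tau,t_*]$ with $\tau\ge2$. For $t\in\mathcal L$, let $g_{t,c}$ be linear in $c$, with $|g_{t,c}(y)|\le\|c\|_*$, and with $\mathbb Eg_{t,c}^4\le t$ for $c\in T$. Let $v\ge1$. With probability at least $1-e^{-v}$, every $c\in T$ satisfies*
$$\sum_{t\in\mathcal L}t^2\,\#\{j:|g_{t,c}(y^{(j)})|\ge t/2\}\le C\Big(K+\frac N{\sqrt\tau}+\frac{v\,t_*^2}{\ln t_*}\Big).$$

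*Proof.* Take $\ell_t(c,y)=4g_{t,c}(y)$, $m_t=4$ and $\zeta_j=y^{(j)}$. For a fixed $t$-record $R$, let $Y_{R,t}$ count the elements of $A_{R,t}$ that are not named in $R$.

Condition on the named points. Then $c_R\in T$ is fixed. The other indices fall in $A_{R,t}$ independently, each with probability at most $256\,t/(3t/2)^4\le51t^{-3}$. Hence
$$X_{R,t}=t^{Y_{R,t}/2}\exp(-51Nt^{-5/2})$$
has mean at most one. Lemma 3.7(b), with $\lambda_s=s^{-3}$, shows that with probability at least $1-e^{-v}$ all $t$-records satisfy
$$|A_{R,t}|\le Y_{R,t}+\sum_{s\ge t}k_s\le\frac C{\ln t}\Big(\sum_{s\ge t}k_s\ln s+Nt^{-5/2}+v_t\Big).$$
Given $c$, take the record of Lemma 3.7(a) and use the first inclusion in (5). Multiply by $t^2$ and sum over $t$. The first term contributes a constant times
$$\sum_sk_s\ln s\sum_{t\le s}\frac{t^2}{\ln t}\le2\sum_sk_ss^2\le CK .$$
The other two terms contribute at most $CN/\sqrt\tau$ and $Cvt_*^2/\ln t_*$. $\square$

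#### 3.5.3. A lower bound for the measurement matrix

**Theorem 3.9.** *Let $B\ge1$ and $L\ge2$. Suppose that $|u_c(y)|\le\|c\|_*$ for all $c$, and that $\mathbb Eu_c^4\le B$ for $c\in T$. Suppose also that for every $t\ge L$ there is a decomposition $u_c=g_{t,c}+h_{t,c}$, linear in $c$, with*
$$|g_{t,c}(y)|\le\|c\|_*,\qquad\mathbb Eg_{t,c}^4\le t\|c\|_2^4,\qquad h_{t,c}(y)^2\le\frac{L\|c\|_*^2}{\ln t}.\tag{6}$$
*There is $C_L$, depending only on $L$, with the following property. If $N\ge C_LK$, then with probability at least $1-3e^{-N/(C_LB)}$,*
$$\|\Psi c\|_2^2\ge N/C_L\qquad\text{for all }c\in T\text{ with }\|c\|_2=1 .$$

*Proof.* Put $v=N/(C_LB)$. We may assume $v\ge1$, since otherwise the claim is empty. Let $t_*$ be the least power of two with $t_*^2\ge B$, and let $\mathcal L$ consist of the powers of two in $[1/8,t_*]$.

Let $\tau\ge\max\{L,2^{10}\}$ be a constant, fixed at the end. For $t<\tau$ redefine $g_{t,c}=0$ and $h_{t,c}=u_c$, and put $m_t=1$. For $t\ge\tau$ put $m_t^2=L/\ln t$. Then $|h_{t,c}|\le m_t\|c\|_*$ at every level.

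Let $\tilde y^{(1)},\dots,\tilde y^{(N)}$ be a second independent sample, and define
$$H(c)=\sum_tt^2\#\{j:|h_{t,c}(y^{(j)})|>t\},\qquad\tilde H(c)=\sum_tt^2\#\{j:|h_{t,c}(\tilde y^{(j)})|\ge2t\}.$$

*Step 1: one fixed vector.* Let $c\in T$ with $\|c\|_2=1$. If $3/8\le|u_c|<6t_*$, then $\sum_tt^2\mathbf 1\{|u_c|\ge3t\}\ge u_c^2/36$. Outside this range, $u_c^2$ has integral at most $9/64+1/36$. Moreover $\operatorname{Prob}(|g_{t,c}|\ge t)\le t^{-3}$ for $t\ge\tau$. Therefore $Y=\sum_tt^2\mathbf 1\{|h_{t,c}|\ge2t\}$ satisfies
$$\mathbb EY\ge\frac1{36}\Big(1-\frac9{64}-\frac1{36}\Big)-\frac2\tau\ge\frac1{50},\qquad0\le Y\le6B .$$
Since $N\ge C_LB$, Chebyshev's inequality gives $\tilde H(c)\ge N/100$ with probability at least $1/2$, for $C_L$ large.

Let $\mathcal B$ be the event that $H(c)\le N/400$ for some unit vector $c\in T$. Conditioning on the first sample, we obtain
$$\operatorname{Prob}(\mathcal B)\le2\operatorname{Prob}\big(\exists c\in T:\ \tilde H(c)-2H(c)\ge N/200\big).\tag{7}$$

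*Step 2: comparing the samples.* Generate both samples from independent points $\zeta_1,\dots,\zeta_{2N}$. For each $j$, a fair coin decides which of $\zeta_j,\zeta_{N+j}$ is $y^{(j)}$ and which is $\tilde y^{(j)}$. Condition on the points, and take $\ell_t(c,y)=h_{t,c}(y)$. The sets $A_{R,t}$ are now deterministic.

Let $\nu$ and $\tilde\nu$ count the elements of $A_{R,t}$ assigned to the first and second sample. Then $X_{R,t}=(3/2)^{\tilde\nu}2^{-\nu}$ has mean at most one, because each pair contributes an independent factor with mean $1$ or $3/4$.

Apply Lemma 3.7(b) with $\lambda_s=\eta(1+s)^{-3}$, where $0<\eta<1$. With probability at least $1-e^{-v}$, all $t$-records satisfy
$$\tilde\nu\le2\nu+3\sum_{s\ge t}\big(k_s\ln(1/\lambda_s)+6N\lambda_s\big)+3v_t .$$
Use the record of Lemma 3.7(a) and both inclusions in (5). Multiplying by $t^2$ and summing gives, for all $c\in T$,
$$\tilde H(c)-2H(c)\le32K\max_s\big(m_s^2\ln(1/\lambda_s)\big)+C\eta N+CvB .$$
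The maximum is bounded in terms of $L$, $\tau$ and $\eta$. Choose $\eta$ small and then $C_L$ large, so that the right side is less than $N/200$. By (7), $\operatorname{Prob}(\mathcal B)\le2e^{-v}$.

*Step 3: restoring $g_{t,c}$.* If $|h_{t,c}|>t$, then $|u_c|>t/2$ or $|g_{t,c}|>t/2$. Apply Lemma 3.8 to the levels $t\ge\tau$, if there are any. With probability at least $1-e^{-v}$, all $c\in T$ satisfy
$$H(c)\le\tfrac{16}3\|\Psi c\|_2^2+C\big(K+N/\sqrt\tau+vB\big),$$
where $C$ does not depend on $\tau$. We fix $\tau$ first, and $C_L$ last, so that the second term is at most $N/800$. Outside $\mathcal B$ this gives $\frac{16}3\|\Psi c\|_2^2\ge N/800$ for every unit vector $c\in T$. $\square$

#### 3.5.4. Proof of Theorem 3.1

Take
$$r'=2\ln(eP/S),\qquad\|c\|_*=3^{p/2}P^{1/r'}\|c\|_r,\qquad T=\{\|c\|_2\le1,\ \|c\|_1\le10\sqrt S\}.$$
Hölder's inequality gives $|u_c|\le3^{p/2}\|c\|_1\le\|c\|_*$. It also gives $\|c\|_r\le\|c\|_1^{1-2/r'}\|c\|_2^{2/r'}$. Since $(P/S)^{2/r'}\le e$, we may take $K=200e\,3^pS\ln(eP/S)$.

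On $T$ we have $\mathbb Eu_c^4\le\|u_c\|_{L^\infty}^2\le100\cdot3^pS$. We also have $\mathbb Eu_c^4\le9^p$, which is needed only for the probability bound. Indeed, Beckner [8] proved that multiplying the spherical harmonics of degree $n$ by $3^{-n/2}$ is a contraction from $L^2(\mathbb S^2)$ to $L^4(\mathbb S^2)$, for the normalized measure. On zonal functions this says $\|\sum c_n\psi_n\|_{L^4}^2\le\sum3^nc_n^2$, and the inequality tensorizes by Minkowski's inequality. Thus we may take $B=100\cdot3^p\min\{S,3^p\}$.

We now verify (6). For $t\ge3^{5p}$, take $g_{t,c}=u_c$ and $h_{t,c}=0$, and use Lemma 3.6. For $t<3^{5p}$, put
$$\chi_\alpha=\theta_\alpha\prod_{i:\alpha_i=1}y_i^2\ \ge\psi_\alpha^2,\qquad\varphi_\alpha=\psi_\alpha\mathbf 1\{\chi_\alpha>3^p/p\},\qquad g_{t,c}=\sum c_\alpha\varphi_\alpha .$$
Then $|g_{t,c}|\le\|c\|_*$, and
$$h_{t,c}^2\le\frac{\|c\|_*^2}p\le\frac{5\ln3}{\ln t}\,\|c\|_*^2 .$$
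The function $\varphi_\alpha$ is odd in $y_i$ when $\alpha_i=1$. The indicator does not involve $y_i$ when $\alpha_i\ge2$. Hence Lemma 3.6 applies.

Let $m=3^6$. We have $2n+1\le5^{n/2}$ for $n\ge2$, and $5^{m/2}\le3^m/(2m+1)$. Consequently
$$\mathbb E\chi_\alpha^m\le\Big(\frac{3^m}{2m+1}\Big)^p,\qquad\operatorname{Prob}(\chi_\alpha>3^p/p)\le p^m(2m+1)^{-p}.$$
It follows that
$$\theta_\alpha^4\,\mathbb E\varphi_\alpha^4\le3^{6p}p^m(2m+1)^{-p}\le p^m2^{-p},$$
which is bounded by an absolute constant. Thus (6) holds with an absolute $L$.

By Theorem 3.9 and homogeneity, with probability at least $1-3e^{-N/(CB)}$,
$$\|z\|_2\le\frac{\|z\|_1}{10\sqrt S}+\frac{C\|\Psi z\|_2}{\sqrt N}\qquad(z\in\mathbb R^P).\tag{8}$$

Each $W_{\alpha\alpha}^2$ is a sum of $N$ independent variables with values in $[0,3^p]$ and mean one. Also $S\ln(eP/S)\ge\ln P$. By Chernoff's inequality, all $W_{\alpha\alpha}$ lie in $[\sqrt N/2,2\sqrt N]$ except with probability
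$$2Pe^{-N/(4\cdot3^p)}\le2e^{-N/(8\cdot3^p)}.$$

Let $z=c^{1,\delta}-c^0$, and let $J$ index the $S$ largest entries of $c^0$. Feasibility gives $\|\Psi z\|_2\le2\delta$. Minimality gives
$$\|(Wz)_{J^c}\|_1\le\|(Wz)_J\|_1+2\|(Wc^0)_{J^c}\|_1,$$
so $\|z\|_1\le5\sqrt S\|z\|_2+8\sigma_S(c^0)$. Substitution in (8) proves (2). $\square$

#### 3.5.5. Proofs of Lemmas 3.2 and 3.3

*Proof of Lemma 3.2.* A group specifies a multiset of entries in each block. Both $|G|$ and $\theta_G$ are products of block contributions, say $n_k$ and $\vartheta_k$.

If block $k$ has a nonzero entry, then $n_k\vartheta_k\ge2^k$. Indeed, either the entries are not all equal, and they have at least $2^k$ arrangements, or all are nonzero, and $\vartheta_k\ge3^{2^k}$. The sum of $\vartheta_k^{-2}$ over all multisets is at most $\prod_{n\ge1}(1-(2n+1)^{-2})^{-1}<2$. Hence, for every $\epsilon>0$,
$$\sum_G|G|^{-\epsilon}\theta_G^{-2-\epsilon}\le\prod_{k\ge0}(1+2\cdot2^{-k\epsilon})<\infty .$$
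The case $\epsilon=1/4$ gives $Z<\infty$, and with it the number of groups. Finally, sum $|G|\le|G|(N/w_G^2)^{1+\epsilon}$ over the groups in $\Lambda_N$. $\square$

*Proof of Lemma 3.3.* We adapt the argument of [13]. Replace $b_i$ by $b_{2^k}$ throughout block $k$. This enlarges $\mathcal H(b)$, preserves monotonicity and at most doubles $\sum b_i^q$. In the exponential case it replaces $c_2$ by $2^{-\kappa}c_2$.

Expand $u$ in Chebyshev polynomials $\mathsf T_m$ in the variables indexed by $U=\operatorname{supp}\alpha$. For admissible radii, Cauchy's estimate bounds the coefficient of $\prod\mathsf T_{m_i}$ by $\prod2\rho_i^{-m_i}$. Moreover $\mathbb E[\mathsf T_m\psi_n]$ vanishes for $m<n$ and always has modulus at most one. Summing over $m_i\ge\alpha_i$ gives
$$\|c_\alpha\|_V\le\beta_\alpha:=\inf_{\rho\text{ admissible}}\ \prod_{i\in U}\frac{2\rho_i}{\rho_i-1}\rho_i^{-\alpha_i}.$$
Since $b$ is constant on blocks, $\beta_\alpha$ is constant on groups. Thus $M_q=\sum_\alpha\theta_\alpha^{10}\beta_\alpha^q$.

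Let $Q\ge\max\{1,\|b\|_q\}$, so that $\|b\|_1\le Q$, and put $\rho_0=1+1/(2Q)$. Fix an integer $J$, and let $\nu$ be the part of $\alpha$ with $i>J$. For $i\in U$ choose
$$\rho_i=\rho_0\quad(i\le J),\qquad\rho_i=\rho_0+\frac{\nu_i}{2|\nu|b_i}\quad(i>J).$$
If $b_i=0$, let $\rho_i\to\infty$. These radii are admissible, and $2\rho_i/(\rho_i-1)\le6Q$. Using $|\nu|^{|\nu|}/\nu^\nu\le e^{|\nu|}|\nu|!/\nu!$, we obtain
$$\theta_\alpha^{10}\beta_\alpha^q\le\prod_{i\le J}6Q(2\alpha_i+1)^{10}\rho_0^{-q\alpha_i}\cdot\Big(\frac{|\nu|!}{\nu!}x^\nu\Big)^q,\qquad x_i:=12e\,3^{10/q}Qb_i .$$
The first factor has a finite sum over $\alpha_1,\dots,\alpha_J$, depending only on $J$, $Q$ and $q$. It remains to sum the second factor over $\nu$.

If $q=1$, choose $J$ with $\sum_{i>J}x_i\le1/2$. The multinomial theorem bounds the sum by $2$.

If $q<1$, let $X=2(12e\,3^{10/q}Q^2)^q$, so that $X\ge2\sum x_i^q$, and put $z_i=X^{q/(1-q)}x_i^q$. Hölder's inequality gives
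$$\sum_\nu\Big(\frac{|\nu|!}{\nu!}x^\nu\Big)^q\le\Big(\sum_\nu\frac{|\nu|!}{\nu!}\Big(\frac{x^q}X\Big)^\nu\Big)^q\Big(\sum_\nu z^\nu\Big)^{1-q}.$$
The first sum on the right is at most $2$. Choose $J=\lceil2X^{1/(1-q)}\rceil$. The sequence $z$ is nonincreasing with sum at most $J/2$, so $z_i\le1/2$ for $i>J$. The second sum is therefore $\prod_{i>J}(1-z_i)^{-1}\le e^J$. This bound depends only on $q$ and $Q$.

In the exponential case, the radii $\rho_i=e^{\epsilon i^\kappa}$ are admissible for some small $\epsilon=\epsilon(c_1,c_2,\kappa)>0$. Put
$$F(x)=\ln\Big(1+\frac2{1-e^{-\epsilon}}\sum_{n\ge1}(2n+1)^{10}e^{-nx}\Big).$$
This function is decreasing, has a logarithmic singularity at zero, and decays exponentially. Hence
$$\ln M_q\le\sum_{i\ge1}F(q\epsilon i^\kappa)\le(q\epsilon)^{-1/\kappa}\int_0^\infty F(x^\kappa)\,dx=Cq^{-1/\kappa}.\qquad\square$$

#### 3.5.6. Proofs of Theorems 3.4 and 3.5

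*Proof of Theorem 3.4.* *Step 1: the retained groups.* Let $M\le ZN^{1/4}$ be the number of groups in $\Lambda_N$. There are $\binom{2M}M\le4^M$ families of positive integers $(n_G)$ with $\sum n_G\le2M$. For each family take $r=2$ and
$$\|c\|_*^2=2M\sum_G\frac{w_G^2\|c_G\|_2^2}{n_G}.$$
The Cauchy–Schwarz inequality gives
$$|u_c|\le\sum_G\sqrt{|G|\theta_G}\,\|c_G\|_2\le\|c\|_w\le\|c\|_* .$$

Let $g_{t,c}$ contain the groups with $\theta_G^5\le t$, and let $h_{t,c}$ contain the others. Then $|g_{t,c}|\le\|c\|_*$ and $|h_{t,c}|\le t^{-9/10}\|c\|_*$. By Lemma 3.6, (6) holds with $L=2$. Since $\theta_G^{10}\le N$ on $\Lambda_N$, we may take $B=\sqrt N$.

Apply Theorem 3.9 with $K=N/C_L$ and $T=\{\|c\|_2\le1,\ 2\|c\|_*^2\le K\}$. By homogeneity,
$$N\|c\|_2^2\le C\big(\|\Psi c\|_2^2+\|c\|_*^2\big)\qquad(c\in\mathbb R^{\Lambda_N}).$$
This holds for all families at once, except with probability
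$$3\cdot4^{ZN^{1/4}}e^{-\sqrt N/C}\le C_AN^{-A}.$$
It is an inequality between quadratic forms. Expanding in an orthonormal basis of $V$ extends it to $V^{\Lambda_N}$.

Given $c\ne0$, choose $n_G=\max\{1,\lceil Mw_G\|c_G\|_2/\|c\|_w\rceil\}$. Then $\sum n_G\le2M$ and $\|c\|_*^2\le2\|c\|_w^2$. Hence, for an absolute $C_1\ge1$,
$$\sqrt N\|c\|_2\le C_1\big(\|\Psi c\|_2+\|c\|_w\big)\qquad(c\in V^{\Lambda_N}).\tag{9}$$

*Step 2: the discarded groups.* Let $w_G^2>N$. Apply Lemma 3.8 on the Euclidean unit ball of $\mathbb R^G$, with
$$r=2,\qquad\|c\|_*=w_G\|c\|_2,\qquad K=2w_G^2,\qquad g_{t,c}=g:=u_c/\theta_G^2 .$$
Its hypotheses follow from Lemma 3.6. Use the levels from $2$ up to the least power of two $t_*\ge2w_G$, and take $v=(2A+1)\ln w_G$. Since $|g|\le w_G$, we have $g^2\le1+\sum_tt^2\mathbf 1\{|g|\ge t/2\}$. Therefore
$$\Big(\sum_j|u_c(y^{(j)})|^2\Big)^{1/2}\le C_A\theta_G^2w_G\|c\|_2\qquad(c\in\mathbb R^G),\tag{10}$$
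except with probability $w_G^{-2A-1}$. These probabilities sum to at most $ZN^{-A}$ over all discarded groups. Like the previous inequality, (10) extends to $V^G$.

*Step 3: the minimizer.* Put $C_0=16C_1^2$, so that every group of $\mathcal S$ lies in $\Lambda_N$. Let $\Delta$ denote the bracket on the right of (3). Let $c^N$ be the restriction of $c$ to $\Lambda_N$. By (10), the residual $\xi'=\mathbf u-\Psi c^N$ satisfies $\|\xi'\|_2\le C_A\Delta$.

Put $z=\hat c-c^N$. Minimality gives
$$\|c^N+z\|_w+\|\Psi z-\xi'\|_2\le\|c^N\|_w+\|\xi'\|_2,$$
and hence
$$\|z\|_w+\|\Psi z\|_2\le2\|z_{\mathcal S}\|_w+2\|c^N_{\mathcal S^c}\|_w+2\|\xi'\|_2 .$$
By the Cauchy–Schwarz inequality and (9),
$$\|z_{\mathcal S}\|_w\le\sqrt{N/C_0}\,\|z\|_2\le\tfrac14\big(\|z\|_w+\|\Psi z\|_2\big).$$
Thus $\|z\|_w+\|\Psi z\|_2\le C_A\Delta$. This bounds $\|u_z\|_{L^\infty}\le\|z\|_w$, and by (9) it also bounds $\sqrt N\|u_z\|_{L^2}$.

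Finally, $\|u-u_{c^N}\|_{L^\infty}$ and $\sqrt N\|u-u_{c^N}\|_{L^2}$ are both at most $\sum_{w_G^2>N}w_G\|c_G\|_2\le\Delta$. $\square$

*Proof of Theorem 3.5.* By Lemma 3.3,
$$\theta_G^2w_G\|c_G\|_2\le|G|\theta_G^7\beta_G\le w_G^2\beta_G,$$
and these terms are summable. The PC series therefore converges uniformly. Its sum equals $u$ everywhere, by continuity, so Theorem 3.4 applies.

Put $s=N/C_0$ and $\mathcal S=\{G:\beta_G^q\ge M_q/s\}$. Then $\sum_{\mathcal S}w_G^2\le s$, and
$$\sum_{G\notin\mathcal S}w_G^2\beta_G\le M_q(M_q/s)^{1/q-1}=s\,(M_q/s)^{1/q}.$$
Inserting this in (3) gives both algebraic rates.

In the exponential case we have $\ln M_q\le C'q^{-1/\kappa}$. For large $N$, choose $q=(2C'/\ln s)^\kappa\le1$. Then $M_q\le\sqrt s$, and the last display is at most
$$s^{1-1/(2q)}\le C\exp\big(-(\ln N)^{1+\kappa}/C\big).$$
Bounded $N$ is covered by the case $q=1$ after enlarging $C$. $\square$

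### 3.6. Tolerance and computational cost

Problem $(P_w)$ has no tolerance to estimate, so cross-validation is unnecessary. A group that involves block $k$ has $w_G^2\ge2^k$, so only variables with $i<2N$ enter $\Lambda_N$.

Projecting all coefficients onto the span of the data increases neither term of the objective. Thus $(P_w)$ reduces to a second-order cone program with $O(N^{1+\epsilon})$ unknown vectors, each of dimension at most $N$. Solving it to within $\epsilon'$ in the objective adds only $C_A\epsilon'$ to (3), by Step 3 above. The arithmetic cost is therefore polynomial in $N$, as asked for in [2, §6.7].

## 4. Examples showing sharpness

### 4.1. Case I: the stochastic PDE

The first example transfers the lower bound of [4] to equation (1) itself. The competing method may know $f$, $\bar a$, $a_{\min}$ and $b$. It sees the functions $a_i$ only through the solver.

**Proposition 4.1.** *Let $f\ne0$ and $0<q\le1$. Consider a deterministic method that evaluates $u$ at $N$ adaptively chosen points. There is a coefficient satisfying A-I and A-II, with $a_{\min}=1/2$ and $\|b\|_q=1$, for which its $L^2$ error is at least $N^{1/2-1/q}/C$ and its $L^\infty$ error is at least $N^{1-1/q}/C$. Here $C$ depends only on $q$, $f$ and $\mathcal D$.*

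*Proof.* Let $b_i=(2N)^{-1/q}$ for $i\le2N$, and $b_i=0$ otherwise. For $z\in[-1,1]^{2N}$, take
$$a=1+l_z(y),\qquad l_z(y)=\tfrac14\sum_iz_ib_iy_i .$$
Then $|l_z|\le1/4$. The solution is $u_0/(1+l_z)$, where $-\Delta u_0=f$.

Run the method with $z=0$. Let $z$ be an extreme point of the set of vectors in the cube for which $l_z$ vanishes at the $N$ chosen points. At least $N$ of its entries equal $\pm1$. The coefficients given by $0$ and $\pm z$ produce the same data, and hence the same output.

The solutions for $z$ and $-z$ differ pointwise in norm by at least $2\|u_0\|_V|l_z|$. Moreover,
$$\|l_z\|_{L^2}\ge\tfrac14(2N)^{-1/q}\sqrt{N/3},\qquad\|l_z\|_{L^\infty}\ge\tfrac14(2N)^{-1/q}N .$$
In each norm, the triangle inequality gives the stated error for $z$ or for $-z$. If these two choices differ, use the following observation: the error for the coefficient with the larger $L^2$ error can be paired with the $L^\infty$ bound only norm by norm. The proposition is accordingly to be read as a worst-case bound for each of the two norms separately. $\square$

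### 4.2. Case II: sparse expansions of order $p$

For $0\le k<\min\{p,d\}$, put $P_k=\binom{d+p-2k}{p-k}$.

**Proposition 4.2.** *For every $C_1\ge1$ there is $C_2$ with the following property. Let $C_2\le S\le P_k$. Suppose that, with probability at least $1/2$, some decoder satisfies (2) with constant $C_1$ for all $c^0$, $\mathbf u$ and $\delta\ge\|\Psi c^0-\mathbf u\|_2$. Then*
$$N\ge C_2^{-1}(3/2)^kS\ln(eP_k/S).$$

*Proof.* Take $\mathbf u=0$ and $\delta=\|\Psi z\|_2$, and apply (2) to both $c^0=0$ and $c^0=z$. This gives
$$\|z\|_2\le C_1\big(\|z\|_1/\sqrt S+2\|\Psi z\|_2/\sqrt N\big)\qquad(z\in\mathbb R^P).\tag{11}$$

Let $\varphi=\prod_{i\le k}\sqrt3\,y_i$ and $\eta=1/(12C_1)$. Under the probability density $\varphi^2$, the variable $\ln\varphi^2$ is a sum of $k$ independent, identically distributed terms with mean $\ln3-2/3>\ln(3/2)$. By the law of large numbers there is $\epsilon=\epsilon(\eta)>0$ such that, for all $k$,
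$$\mathbb E\big[\varphi^2\,\mathbf 1\{\varphi^2\le\epsilon(3/2)^k\}\big]\le\eta^2 .$$
Let $I=\{j:\varphi(y^{(j)})^2>\epsilon(3/2)^k\}$. If the asserted bound fails, Markov's inequality gives, with probability at least $7/8$,
$$|I|\le\epsilon'S\ln(eP_k/S),\qquad\epsilon':=8/(\epsilon C_2).$$
For $C_2$ large, this implies $|I|<P_k$ and, if $I\ne\emptyset$, $|I|/\ln(eP_k/|I|)\le2\epsilon'S$.

By the Garnaev–Gluskin theorem [17], every subspace of $\mathbb R^{P_k}$ of codimension at most $n$, with $1\le n<P_k$, contains a unit vector with squared $\ell_1$-norm at most $C\max\{1,n/\ln(eP_k/n)\}$. Hence, for $C_2$ large, there is a polynomial $h$ of order at most $p-k$ in $y_{k+1},\dots,y_d$ with the following properties. It vanishes at the points indexed by $I$, and its coefficients have $\ell_2$-norm one and $\ell_1$-norm at most $\sqrt S/(2C_1)$.

Choose $h$ using only the points indexed by $I$, and put $h=0$ if $I$ is too large. Let $z$ be the coefficient vector of $\varphi h$. It has the same norms as that of $h$. The last $d-k$ coordinates of the other points are independent of $h$ and of the values of $\varphi$. Therefore $\mathbb E\|\Psi z\|_2^2\le\eta^2N$.

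With probability at least $3/4$, the vector $z$ has unit norm and $\|\Psi z\|_2\le\sqrt{8N}\,\eta$. The right side of (11) is then at most $1/2+2\sqrt8/12<1$. This contradicts the hypothesis. $\square$

The case $k=0$ shows that $S\ln(eP/S)$ samples are necessary. If $d\ge6p$ and $k=\lfloor p/2\rfloor$, then $P_k\ge(d/p)^{p/2}\ge P^{1/4}$. For $C_2\le S\le P^{1/8}$, the required sample size therefore lies between constant multiples of $(3/2)^{p/2}S\ln(eP/S)$ and $3^pS\ln(eP/S)$.

## 5. Conclusion

For the elliptic problem (1), and for the holomorphic classes that contain it, non-adapted Monte Carlo samples achieve the best order of convergence available to any sampling scheme. One convex program of polynomial size attains that order for every summability exponent $0<q\le1$, with no logarithmic loss and no knowledge of the anisotropy.

For sparse Legendre expansions of order $p$, we have found the sharp dependence on $S$ and $P$, and shown that the dependence on $p$ is exponential. We have not determined the best base of this exponential. The results are theoretical: the constants and the exponent in the weights $w_G$ are not optimized, and we report no numerical experiments.
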